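\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hc}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ta}{\theta}
\newcommand{\de}{\delta}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\0}{\emptyset}
\newcommand{\dia}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\imp}{\operatorname{Imp}}

\begin{document}

\title{Quadratic Cremer Julia sets are dendroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a quadratic polynomial with an irrationally neutral fixed point, and let $H$ be its Mother Hedgehog. We show that the impression of an external angle is a point unless the angle eventually maps into the Sturmian Cantor set, in which case the impression lies in an iterated preimage of $H$. It follows that the filled-in Julia set is arcwise connected. In the Cremer case, where every locally connected monotone model is a point, the Julia set is a dendroid. It consists of a tree of copies of $H$ and of the ends of this tree, and on the set of ends $f$ is conjugate to angle doubling. No arithmetic condition on the rotation number is needed.
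\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Much of our knowledge of polynomial Julia sets comes from their models. A locally connected Julia set is a quotient of the circle, and the polynomial acts on it as a quotient of $z\mapsto z^d$. Kiwi \cite{kiwi04} showed that in the absence of irrationally neutral cycles a model of this kind is still available as a monotone image of the Julia set. Blokh, Curry and Oversteegen \cite{bco11} then proved that every connected polynomial Julia set has a finest locally connected model, and determined when this model is a point. That happens already for a quadratic polynomial with a Cremer fixed point \cite{bo10}. For such a polynomial locally connected models carry no information, and a description of another kind is required.

Consider the polynomial $f(z)=f_\ta(z)=e^{2\pi i\ta}z+z^2$ with irrational $\ta\in(0,1)$. Denote by $J$ its Julia set, by $K$ its filled-in Julia set, and by $U_\infty$ its basin of infinity. The fixed point $\al=0$ is a \emph{Siegel point} if $f$ is linearizable near $\al$, and a \emph{Cremer point} otherwise. In the Cremer case $J=K$. The \emph{impression} $\imp(t)$ of an angle $t\in\R/\Z$ is the set of limits of sequences in $U_\infty$ whose B\"ottcher coordinates tend to $e^{2\pi it}$. Impressions are continua or points, and they cover $J$. Let $C_\ta$ be the \emph{Sturmian Cantor set}, the minimal set on which angle doubling has rotation number $\ta$ \cite{bs94}. Call $t$ \emph{eventually Sturmian} if $2^nt\in C_\ta$ for some $n\ge0$. Such angles form a set of Hausdorff dimension zero.

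In \cite{mil92} Milnor asked whether a Cremer Julia set contains an arc joining $\al$ to its other preimage, and asked for a plausible topological model of the whole set. The first results were mostly negative. The Julia set is not locally connected, and its critical point is not accessible \cite{kiwi00}. Blokh and Oversteegen \cite{bo06} showed that either almost every impression is a point, or every impression contains $\al$. With Buff and Ch\'eritat \cite{bbco10} they found rotation numbers for which the first possibility holds. It is also known that a connected quadratic Julia set need not be arcwise connected \cite{sor00}.

Much more is now known about the postcritical set. P\'erez-Marco \cite{pm97} found invariant continua around $\al$, called \emph{hedgehogs}. For rotation numbers of high type Cheraghi \cite{che25} described the topology of the postcritical set. For all $\ta$, Dudko and Lyubich \cite{dl22,dl26} constructed the \emph{Mother Hedgehog} $H$ (the term comes from \cite{chi08}). It contains the critical orbit and is a union of arcs issuing from $\al$. Dudko and Lim \cite{dlim26} obtained uniform bounds for the individual copies of $H$ among its preimages, which they call \emph{hoglets}. These results do not describe the rest of $J$. Hoglets form infinite chains, and such a chain could oscillate or accumulate on a continuum. For Siegel points of bounded type, and of almost every type, this was ruled out in the course of proving local connectivity \cite{pet96,yam99,pz04}.

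The purpose of this paper is to describe the rest of $J$ for every $\ta$. Set
\[
T_n=f^{-n}(H),\qquad T=\bigcup_{n\ge0}T_n .
\]
The following is the main result of Section~\ref{impr}.

\begin{thm}\label{main1}
Let $\ta$ be irrational. If $t$ is eventually Sturmian, then $\imp(t)\subset T_n$ for some $n$. Otherwise $\imp(t)$ is a single point $z(t)$, and $z(t)\notin T$.
\end{thm}

Let $\mathcal E$ be the set of angles which are not eventually Sturmian, and let $E=\{z(t):t\in\mathcal E\}$. In Section~\ref{struct} we prove the next two theorems.

\begin{thm}\label{main2}
Let $\ta$ be irrational. Then $K$ is arcwise connected and is the disjoint union of $T$ and $E$. The map $t\mapsto z(t)$ is a homeomorphism of $\mathcal E$ onto $E$ which conjugates angle doubling to $f$.
\end{thm}

A \emph{dendroid} is an arcwise connected continuum in which any two subcontinua have connected intersection. Two points of a dendroid are joined by exactly one arc. An \emph{endpoint} is a point which is not interior to any arc. By an \emph{infinite chain} we mean a sequence of hoglets in which the first one is attached to $H$ and each of the others is attached to the previous one (see Section~\ref{prel}).

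\begin{thm}\label{main3}
Let $\al$ be a Cremer point. Then $J$ is a dendroid, and all points of $E$ are its endpoints. Every infinite chain of hoglets converges to a point of $E$, and every point of $E$ is the limit of exactly one infinite chain.
\end{thm}

Thus a Cremer Julia set is a tree of copies of $H$ together with one point for each end of the tree. In particular, it has the fixed point property and contains no indecomposable continuum, and each of its non-degenerate subcontinua meets $T$.

The analytic input consists of the bounds from \cite{dl22,dlim26}, recalled in Section~\ref{prel}. They imply that hoglets of high generation are small. In Section~\ref{pieces} we approximate $f$ by Siegel polynomials of bounded type and cut the plane along the chain used by Petersen \cite{pet96}. The boundary of a piece obtained by pulling back may pass through arbitrarily many hoglets, so we cannot add up their diameters. We show instead that for suitable pieces all these hoglets are joined to a single one in a bounded number of short steps. In Section~\ref{impr} we show that each angle in $\mathcal E$ has infinitely many suitable pieces.

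Let us also say what is not proved. We treat only quadratic polynomials with a neutral fixed point, and we add nothing to what is known about $H$ itself. We do not determine how limbs accumulate on hoglets (see Proposition~\ref{limb}), and so we do not classify Cremer Julia sets up to homeomorphism.

\section{Hedgehogs and hoglets}\label{prel}

Denote by $c$ the critical point of $f$, by $\be$ the repelling fixed point, and by $\iota(z)=2c-z$ the symmetry of $f$. Let $G$ be the Green function of $K$, and let $R_0$ be the external ray of angle $0$, which lands at $\be$. We refer to \cite{mil06} for the standard facts.

Let $p_j/q_j$ be the convergents of $\ta$ and $a_j$ its partial quotients. Set $\de_j=q_j\ta-p_j$ and $l_j=|\de_j|$. The signs of the $\de_j$ alternate, and $l_{j-1}=a_{j+1}l_j+l_{j+1}$. Write $\{x\}$ for the fractional part of $x$ and $\|x\|$ for its distance to $\Z$. Call $r>0$ a \emph{positive (negative) record} if $r\ta$ is closer to $\Z$ from the right (left) than $\rho\ta$ is for every $0<\rho<r$. We use two classical facts. First,
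\begin{equation}\label{best}
\|r\ta\|\ge l_{j-1}\qquad\text{for }0<|r|<q_j .
\end{equation}
Second, apart from $r=1$ the records are the numbers
\begin{equation}\label{record}
r=q_{i-1}+mq_i,\qquad 1\le m\le a_{i+1}.
\end{equation}
The record \eqref{record} has the sign of $\de_{i-1}$, and the corresponding distance to $\Z$ is $l_{i-1}-ml_i$.

We need three theorems. The first one is stated in \cite[\S1]{dl22} and proved in \cite{dl22,dl26}.

\begin{thm}\label{hedge}
For each irrational $\ta$ there is a non-separating continuum $H=H_\ta$ which contains $\al$ and $c$, is mapped by $f$ homeomorphically onto itself, and has the following properties.
\begin{enumerate}
\item $H$ depends continuously on $\ta$ in the Hausdorff metric. It contains the Siegel disk if there is one. For $\ta$ of bounded type it is the closed Siegel disk, which is a quasidisk.
\item $H$ is a union of arcs $I_\phi$ issuing from $\al$, indexed by a subset of $\R/\Z$ and disjoint apart from $\al$, with $f(I_\phi)=I_{\phi+\ta}$.
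\end{enumerate}
\end{thm}

In particular, $H$ is arcwise connected and $\al$ is its only periodic point. For $\ta$ of bounded type let $h:\R/\Z\to\partial H$ be the orientation preserving homeomorphism with $h(0)=c$ and $f(h(x))=h(x+\ta)$.

\begin{thm}[{\cite[Theorem 1.1]{dl22}}]\label{outer}
Let $\ta$ be of bounded type, and let $L,I,R$ be the $h$-images of three consecutive intervals of length $l_j<1/3$. Then the extremal distance between $L$ and $R$ in $\hc\sm H$ is bounded by an absolute constant.
\end{thm}

In \cite{dl22} this number appears as the extremal width of the dual family of curves, which join $I$ to $\partial H\sm(L\cup I\cup R)$.

Set $H'=\iota(H)$. Since $f$ is one-to-one on $H$, we have $H\cap H'=\{c\}$ and $T_1=H\cup H'$. The critical values of all iterates of $f$ lie in $H\sm\{c\}$. Hence $f^{-n}(H')$ has $2^n$ components, and each is mapped by $f^n$ homeomorphically onto $H'$. They are the \emph{hoglets of generation $n$}. The \emph{root} of such a hoglet is its point which $f^n$ sends to $c$.

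The set $T_n$ is a non-separating continuum made of $H$ and the hoglets of generation less than $n$. A hoglet of generation $n$ meets $T_n$ only at its root. Since $c$ is not periodic, the root belongs to exactly one of the sets making up $T_n$, and we say that the hoglet is \emph{attached} to that set. Thus no point lies in more than two hoglets. In each generation exactly one hoglet is attached to $H$, and the others are disjoint from $H$.

\begin{thm}[{\cite[Theorem A]{dlim26}}]\label{bubble}
There are absolute constants $M$ and $M'$ with the following property. If $\ta$ is of bounded type, then there is a closed quasidisk $\widehat H\supset H$ of diameter at most $M'$ such that each hoglet of generation $n$ lies in a closed $M$-quasidisk which $f^{n+1}$ maps homeomorphically onto $\widehat H$.
\end{thm}

This is the shape control in \cite[Theorem A(1)]{dlim26}. The bound $M'$ follows from part (2a) of the same theorem.

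From now on $\ta$ is a fixed irrational number, and $\tau$ \emph{always denotes a number of bounded type close to $\ta$}. The inverse branches of $f^n$ are defined on a Jordan disk around $H'$ and depend continuously on the parameter. So, for fixed $n$, the hoglets of generation $n$ of $f_\tau$ converge to those of $f_\ta$ as $\tau\to\ta$, and so do their roots. Let $\eta_N$ be the supremum of the diameters of hoglets of $f_\ta$ of generation at least $N$.

\begin{lem}\label{null}
$\eta_N\to0$ as $N\to\infty$.
\end{lem}

\begin{proof}
Suppose that hoglets $B^k$ of generations $n_k\to\infty$ have diameters greater than some $d>0$. For fixed $k$ and $\tau$ close to $\ta$, Theorem~\ref{bubble} encloses the corresponding hoglet of $f_\tau$ in a uniformly bounded $M$-quasidisk. This quasidisk contains a round disk whose radius depends only on $d$ and $M$. Passing to a subsequence in $k$, we find a disk $U$ which, for every $k$, lies in these quasidisks along some sequence $\tau\to\ta$. Then the maps $f^{n_k+1}$ are uniformly bounded on $U$, so $U\subset K$.

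This is impossible if $\al$ is a Cremer point. Otherwise take $u\in U$. Its orbit enters the Siegel disk, so $f^{n_k+1}(u)\in H$ for large $k$. Fix such a $k$. As $H_\tau\to H$, there are points $u_\tau\to u$ with $f_\tau^{n_k+1}(u_\tau)\in H_\tau$. The map $f_\tau^{n_k+1}$ is one-to-one on the quasidisk, so $u_\tau$ lies in the hoglet. Hence $u\in B^k$ for all large $k$, a contradiction.
\end{proof}

Set $B_0=H'$, and let $B_{m+1}$ be the component of $f^{-1}(B_m)$ attached to $B_m$. Put
\[
\Sigma=\bigcup_{m\ge1}B_m\ \cup\ \{\be\}\ \cup\ \bigl(R_0\cap\{G\le1\}\bigr).
\]

\begin{lem}\label{spine}
The hoglets $B_m$ converge to $\be$. There is a Jordan disk $W$ with $\ol W\cap H=\0$ which contains $\Sigma$, and also contains the set $\Sigma$ of $f_\tau$ for all $\tau$ close to $\ta$.
\end{lem}

\begin{proof}
Join the roots of $B_1$ and $B_2$ by an arc in $B_1$ and pull it back to $B_2,B_3,\dots$. We get a path $p$ with $f(p(x+1))=p(x)$. By Lemma~\ref{null} its limit set is a connected set of fixed points. By the Snail Lemma \cite[Lemma 16.2]{mil06} this set is not $\{\al\}$. Hence $B_m\to\be$.

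Thus $\Sigma$ is a continuum disjoint from $H$. Since $H$ meets $J=\partial U_\infty$, it lies in the unbounded component of $\C\sm\Sigma$. So there is a Jordan disk $W\supset\Sigma$ with $\ol W\cap H=\0$.

Choose a small disk $\Delta\subset W$ around $\be$ which the local inverse branch of $f$ maps compactly into itself. Choose $m$ with $B_m\cup B_{m+1}\subset\Delta$. For $\tau$ close to $\ta$ these properties persist, and $B_1,\dots,B_m$ stay in $W$. All further hoglets of the chain are images of $B_m$ under iterates of the local branch, so they lie in $\Delta$. Finally, the closure of a ray landing at a repelling fixed point moves continuously with the parameter \cite[Appendix B]{gm93}.
\end{proof}

\section{Pieces for Siegel polynomials of bounded type}\label{pieces}

In this section all objects, including $q_j$ and $l_j$, refer to $f=f_\tau$. Constants denoted by $C$ depend only on $\ta$. Fix $j_0\ge2$ such that $3l_j<\min(\tau,1-\tau)$ for all $j\ge j_0$ and all $\tau$ close to $\ta$.

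\subsection{Pieces and intervals}

Set
\[
\Gamma=\bigcup_{m\ge0}B_m\cup\{\be\}\cup R_0,\qquad D=\C\sm(H\cup\Gamma),\qquad Q=D\cap\{G<1\}.
\]
The domains $D$ and $Q$ are simply connected. The boundary of $Q$ is locally connected, by Lemmas~\ref{null} and~\ref{spine} applied to $\tau$. So inverse branches of iterates of $f$ on $Q$ extend continuously to its Carath\'eodory boundary. This boundary consists of the \emph{base} $h((0,1))$ and a closed arc $Y$. The arc $Y$ starts at $c$ and follows $\partial B_0$, one side of $\Sigma$, the equipotential $\{G=1\}$, the other side of $\Sigma$, and $\partial B_0$ again.

Since $f(H\cup\Gamma)=H\cup\Gamma$, there are two inverse branches $g_0,g_1:D\to D$ of $f$, and they map $Q$ into itself. The branch $g_b$ acts on external angles in $(0,1)$ by $t\mapsto(t+b)/2$. Their images are separated by the set $\iota(\Gamma)\sm H$, which is attached to $H$ at $h(1-\tau)$. Therefore
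\begin{equation}\label{branches}
g_0(h(x))=h(x-\tau)\ \text{ on }[\tau,1],\qquad
g_1(h(x))=h(x-\tau+1)\ \text{ on }[0,\tau].
\end{equation}
Each branch sends the rest of the closed base into the part of $Y$ lying on $\partial B_0\sm\{c\}$.

Fix a sequence of binary digits $w_0,w_1,\dots$. We call integers $s\le0$ \emph{times}, so that pulling back makes time increase. Define
\[
F_0=\mathrm{id},\quad F_{s-1}=F_s\circ g_{w_{|s|}},\qquad
y_0=0,\quad y_{s-1}=y_s-\tau+w_{|s|},
\]
and put
\[
Q_s=F_s(Q),\qquad X_s=F_s(Y),\qquad A_s=(y_s,y_s+1)\subset\R .
\]
The \emph{pieces} $Q_s$ are nested: $Q_{s-1}\subset Q_s$. We have $y_r-y_s\equiv(r-s)\tau \pmod 1$, so different intervals have no common endpoints. Parameterize the image of the closed base by
\[
\ph_s:\ol{A_s}\to K,\qquad \ph_s(x)=F_s(h(x-y_s)).
\]
Then $\ph_s$ sends the endpoints of $A_s$ into $X_s$, and
\begin{equation}\label{bd}
\partial Q_s\subset X_s\cup\ph_s(\ol{A_s}).
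\end{equation}

\begin{defn}
The \emph{exit time} of a point $x\in\ol{A_s}$ is the least $r$ such that $s<r\le0$ and $x\notin A_r$, if there is one.
\end{defn}

\begin{lem}\label{exit}
Let $x\in\ol{A_s}$. If $x$ has no exit time, then $\ph_s(x)\in H$. If $x$ has exit time $r$, then $\ph_s(x)$ lies in $X_r$ and in a hoglet of generation $|r|$, and $\ph_s(x)\notin H$ unless $x$ is an endpoint of $A_r$. In particular, if an endpoint of $A_s$ has exit time $r$, then $X_s\cap X_r\ne\0$. Also, $X_{s-1}\cap X_s\neq\0$ for all $s$.
\end{lem}

\begin{proof}
By \eqref{branches}, $\ph_{r-1}=\ph_r$ on $\ol{A_{r-1}}\cap\ol{A_r}$. The set $\ol{A_{r-1}}\sm A_r$ is sent by $\ph_{r-1}$ to the $F_r$-image of the part of $Y$ lying on $\partial B_0$, and only its point in $\ol{A_r}$ goes to a root. Since $\ph_0=h$, all claims but the last follow. The last one holds because one endpoint of $A_{s-1}$ is not in $A_s$.
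\end{proof}

\begin{lem}\label{sizeX}
The set $X_s$ is contained in the union of $f^{-|s|}(\ol W\cup\{G=1\})$ and the hoglets of generation $|s|$ with roots $\ph_s(y_s)$ and $\ph_s(y_s+1)$. Its diameter is at most $C$ times the largest diameter of a hoglet of generation $|s|$.
\end{lem}

\begin{proof}
The first claim follows from the description of $Y$ and Lemma~\ref{spine}. Let $Y_0$ be the part of $Y$ between its two arcs on $\partial B_0$. A Jordan disk slightly larger than $W$ is disjoint from $H_\tau$ for all $\tau$ close to $\ta$. Also, the equipotential has bounded hyperbolic length in $U_\infty$. So each subarc of $Y_0$ is homotopic in $\C\sm H$, with fixed ends, to a path of hyperbolic length at most $C$.

The map $f^{|s|}:\C\sm T_{|s|}\to\C\sm H$ is a covering. Hence $F_s(Y_0)$ has hyperbolic diameter at most $C$ in $\C\sm T_{|s|}$. It contains a point of a hoglet $B$ of generation $|s|$, and this point is within distance $\dia(B)$ of $T_{|s|}$. Since $T_{|s|}$ is a non-separating continuum of diameter at least $1/2$, the Koebe theorem gives $\dia F_s(Y_0)\le C\dia(B)$. As $X_s$ is connected, the lemma follows.
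\end{proof}

\subsection{Short steps between the sets $X_s$}

The next lemma is the only place where Theorem~\ref{outer} is used.

\begin{lem}\label{close}
Let $j\ge j_0$ and $s'=s+q_j\le0$. Suppose that $A_s\cap A_{s'}$ has length $l_j$ and meets $A_r$ for all $s<r<s'$. Then
\begin{equation}\label{closeeq}
\dist(X_s,X_{s'})\le C\min(\dia X_s,\dia X_{s'}).
\end{equation}
\end{lem}

\begin{proof}
Write $l=l_j$. We assume that $A_s\cap A_{s'}=(e-l,e)$, where $e$ is the right endpoint of $A_s$. The other case is symmetric, with $g_0$ in place of $g_1$ below.

Let $s<r<s'$. The point $e-l$ is an endpoint of $A_{s'}$, so by \eqref{best} the endpoints of $A_r$ are at distance more than $l$ from it. Hence $A_r\supset[e-2l,e]$. Thus all points of $[e-2l,e-l]$ have exit time $s'$.

Consider three consecutive arcs of the base,
\[
L=h([\tau-2l,\tau-l]),\qquad I=h([\tau-l,\tau]),\qquad R=h([\tau,\tau+l]),
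\]
and the branch $F=F_s\circ g_1$. By \eqref{branches} and Lemma~\ref{exit},
\[
F(R)\subset X_s,\qquad F(L)=\ph_s([e-2l,e-l])\subset X_{s'} .
\]

Set $\Lambda=L\cup I\cup R$, and let $\mu$ be harmonic measure in $\hc\sm H$ seen from $\infty$. Let $\Lambda'$ be the preimage of $\Lambda$ in $\partial H$. In $\hc\sm T_1$ the set $\Lambda'\cup\iota(\Lambda')$ has harmonic measure $\mu(\Lambda)$ from $\infty$. By symmetry and monotonicity, $\mu(\Lambda')\ge\mu(\Lambda)/2$. By the choice of $j_0$ the arcs $\Lambda$ and $\Lambda'$ are disjoint, so $\mu(\Lambda)\le2/3$.

Let $V$ be the set of points of $\hc\sm H$ from which $\Lambda$ has harmonic measure greater than $3/4$. Then $\infty\notin V$. Map $\hc\sm H$ conformally onto the upper half-plane so that $L$ and $R$ become $[0,1]$ and $[b,\infty]$, in some order. By Theorem~\ref{outer}, $b$ is bounded by an absolute constant. The set $V$ becomes the sector $0<\arg z<\pi/4$. Applying $z\mapsto z^4$, we see that the extremal distance between $L$ and $R$ in $V$ is bounded as well.

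The domain $V$ is simply connected and contains no critical values of iterates of $f$. Hence it carries a univalent inverse branch of $f^{|s|+1}$ which agrees with $F$ along $\Lambda$. This branch produces a family of curves of bounded extremal length joining $X_s$ to $X_{s'}$. If \eqref{closeeq} failed for a large $C$, all these curves would cross a round annulus of large modulus around the smaller of the two sets, a contradiction.
\end{proof}

Call two sets $X_s,X_{s'}$ \emph{close} if they satisfy \eqref{closeeq}. Sets which intersect are close.

When $a_{i+1}$ is large, the boundary of a piece runs through a long string of sets $X_r$, one for each record \eqref{record}. The next lemma lets us avoid walking along this string. Each of its members is close to another set $X_{r'}$, and all these other sets are attached to one and the same set.

\begin{lem}\label{gate}
Let $e$ be an endpoint of $A_s$, let $s+k\le1$, and suppose that $e\in A_{s+\rho}$ for $0<\rho<k$. Suppose that $x\in\ol{A_s}$ has exit time $s+r$, where $q_{j_0+1}<r<k$. Then $r=q_{i-1}+mq_i$ is a record with $i>j_0$, and $e+\de_{i-1}\in A_s$. Moreover, the following holds.
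\begin{enumerate}
\item If $q_i+q_{i+1}<k$, then consecutive sets in the list
\[
X_{s+r},\quad X_{s+mq_i},\quad X_{s+q_i+q_{i+1}},\quad X_{s+q_{i+1}},\quad X_s
\]
are close.
\item If $q_i+q_{i+1}\ge k$ and $s+k=1$, then $X_{s+r}$ is close to $X_{s+mq_i}$, and $X_{s+mq_i}$ meets $H$.
\end{enumerate}
In both cases, for each set $X_\rho$ named, $A_\rho$ has an endpoint within $l_{i-1}$ of $e$.
\end{lem}

\begin{proof}
By symmetry assume that $e$ is the right endpoint, and translate the line so that $e=0$. Then
\[
A_s=(-1,0),\qquad A_{s+\rho}=(\{\rho\tau\}-1,\{\rho\tau\})\quad\text{for }0<\rho<k .
\]
The left endpoint of $A_{s+r}$ is the first one to reach $x$, so $r$ is a negative record. Hence it has the form \eqref{record} with $i>j_0$ and $\de_{i-1}<0<\de_i$.

The intervals $A_{s+mq_i}$ and $A_{s+r}$ intersect in $(ml_i-l_{i-1},ml_i)$, and their times differ by $q_{i-1}$. All intermediate intervals contain $0$. By Lemma~\ref{close}, $X_{s+r}$ is close to $X_{s+mq_i}$.

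Now follow the endpoint $ml_i$ of $A_{s+mq_i}$. For $mq_i<\rho<k$ it lies outside $A_{s+\rho}$ exactly when $(\rho-mq_i)\tau\in(-ml_i,0)$ modulo $1$. Write $a=a_{i+1}$. The negative record $q_{i-1}+(a-m)q_i$ has distance $l_{i+1}+ml_i>ml_i$, and the next negative record has distance $l_{i+1}+(m-1)l_i<ml_i$. So the first $\rho$ with this property is
\[
mq_i+q_{i-1}+(a-m+1)q_i=q_i+q_{i+1},
\]
which does not depend on $m$.

In case (2) the point $ml_i$ therefore has no exit time, and $X_{s+mq_i}$ meets $H$ by Lemma~\ref{exit}. In case (1) the same lemma shows that $X_{s+mq_i}$ meets $X_{s+q_i+q_{i+1}}$. Furthermore,
\[
A_s\cap A_{s+q_{i+1}}=(-l_{i+1},0),\qquad
A_{s+q_{i+1}}\cap A_{s+q_i+q_{i+1}}=(-l_{i+1},l_i-l_{i+1}),
\]
so two more applications of Lemma~\ref{close} prove (1). The last claim is clear from the endpoints just listed.
\end{proof}

If the exit time is $s+r$ with $r\le q_{j_0+1}$, then $X_{s+r}$ is joined to $X_s$ by the sets $X_s,X_{s+1},\dots,X_{s+r}$. Their number is bounded in terms of $\ta$, and consecutive ones intersect. Together with Lemma~\ref{gate} this gives the following.

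\begin{cor}\label{star}
Let $e$ be an endpoint of $A_s$, and let $e\in A_{s+\rho}$ for $0<\rho<k$. Suppose that $e+\de_j\in A_s$ and $q_{j-1}+q_j<k$, and that $X_s,\dots,X_{s+k-1}$ have diameters at most $\eps$. Then $\dist(\ph_s(x),X_s)\le C\eps$ for all $x\in\ol{A_s}$ with $|x-e|\ge l_j$.
\end{cor}

\begin{proof}
Such a point $x$ is not in $A_{s+q_j}$, so its exit time is $s+r$ with $r\le q_j$. If $r>q_{j_0+1}$, then $i\le j-1$ in Lemma~\ref{gate}, and case (1) applies.
\end{proof}

\section{Impressions of external angles}\label{impr}

We return to $f_\ta$. Let $t$ be an angle with binary digits $w_0,w_1,\dots$. Define $y_s$ and $A_s$ as above, with $\ta$ in place of $\tau$. A common point $\xi$ of all the $\ol{A_s}$ yields an orbit $x_n=\xi-y_{-n}\in[0,1]$ of the rotation by $\ta$, with $x_{n+1}=x_n+\ta-w_n$. The digit sequences coding such orbits are exactly those of the angles in $C_\ta$ \cite{bs94}.

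\begin{defn}
A \emph{conflict} is a pair of times $s<s'$ with $A_s\cap A_{s'}=\0$. Its \emph{length} is $s'-s$.
\end{defn}

Pairwise intersecting closed intervals have a common point. Hence $t$ is eventually Sturmian if and only if for some $N$ there are no conflicts with $s'\le-N$.

Let $S_s$ be the set of points of $U_\infty$ with $G<2^s$ whose external angle lies in the open dyadic interval determined by the first $|s|$ digits of $t$. If $t$ is not dyadic, then $\imp(t)\subset\ol{S_s}$ for all $s$. For $f_\tau$ the corresponding set lies in $Q_s$. Since B\"ottcher coordinates depend continuously on the parameter, we have:
\begin{equation}\label{sector}
\text{each point of $S_s$ lies in $Q_s$ for all $\tau$ close enough to $\ta$.}
\end{equation}

We choose times using $\ta$, and then apply the results of Section~\ref{pieces} to $\tau$. Each choice involves finitely many strict inequalities between endpoints of intervals, and finitely many $q_j$. So it remains valid for $\tau$ close enough to $\ta$. Also, by Lemma~\ref{sizeX}, given $s\le-N$ and $\tau$ close enough to $\ta$,
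\begin{equation}\label{eta}
\dia X_r\le C\eta_N\qquad\text{for } s\le r\le-N .
\end{equation}

\subsection{Angles which are not eventually Sturmian}

\begin{prop}\label{small}
Suppose that $t$ is not eventually Sturmian. Then there is a constant $C_t$ with the following property. For each large $N$ there is a time $s$ such that $[s,-N]$ contains a conflict and $\dia Q_s\le C_t\eta_N$ for all $\tau$ close enough to $\ta$.
\end{prop}

\begin{proof}
Since $Q_s$ is bounded, it suffices to estimate the diameter of the right side of \eqref{bd}. Let $k=k(N)$ be the least length of a conflict with both times at most $-N$, and let $(s,s+k)$ be such a conflict. The function $k(N)$ is non-decreasing.

Suppose that it is bounded. Every point of $\ol{A_s}$ has exit time at most $s+k$. By Lemma~\ref{exit}, $\partial Q_s$ lies in the connected set $X_s\cup\dots\cup X_{s+k}$, and \eqref{eta} gives the claim. So from now on we assume that $k(N)\to\infty$.

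Reflecting the line changes the signs of $\ta$ and of all the $\de_j$ and does not affect the argument. So we may assume that $A_{s+k}$ lies to the right of $A_s$. Translate the line so that $A_s=(-1,0)$. By the minimality of $k$, each $A_{s+r}$ with $0<r<k$ meets both $A_s$ and $A_{s+k}$. Hence
\begin{equation}\label{contain}
A_{s+r}\supset[0,y_{s+k}]\qquad\text{for }0<r<k .
\end{equation}
It follows that $y_{s+k}=\{k\ta\}$ and that $k$ is a positive record. Thus
\[
k=q_j+mq_{j+1},\qquad \de_j>0,\qquad 1\le m\le a_{j+2}.
\]

\smallskip
\noindent\textbf{Case 1:} $m\ge2$.
\smallskip

Apply Corollary~\ref{star} with $e=0$ and the index $j+1$. It shows that $\ph_s([-1,-l_{j+1}])$ lies within $C\eta_N$ of $X_s$. Since $k\le q_{j+2}$, \eqref{best} shows that all points of $(-l_{j+1},0]$ have exit time $s+k$. So $\ph_s$ sends them into $X_{s+k}$, which meets $X_s$. Hence $\dia Q_s\le C\eta_N$.

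\smallskip
\noindent\textbf{Case 2:} $m=1$.
\smallskip

Here Corollary~\ref{star} with the index $j+1$ does not apply at time $s$. We find an earlier time at which it applies with the index $j$. Write $q=q_j$, $l=l_j$ and $l'=l_{j+1}$, so that $k=q+q_{j+1}$. We have $y_{s+r}=\{r\ta\}-1$ for $0\le r<k$ and $y_{s+k}=l-l'$. By \eqref{best}, $\{r\ta\}<1-l$ for $0\le r<q_{j+1}$. Therefore the relation
\begin{equation}\label{period}
y_{r+q}=y_r+l
\end{equation}
holds for $s\le r\le s+q_{j+1}$. If it also held for all $r<s$, then $(s-nq,s-nq+k)$ would be a conflict for every $n\ge0$, contrary to $k(N)\to\infty$.

Let $u<s$ be the largest time at which \eqref{period} fails. Since it holds at $u+1$, the recursion for $y_r$ gives $y_{u+q}=y_u+l\pm1$. The plus sign would give a conflict of length $q<k$. So, after translating the line anew, we have
\[
A_u=(0,1),\qquad A_{u+q}=(l-1,l).
\]
For $0<r<q$ the interval $A_{u+r}$ meets both of these intervals, by the minimality of $k$. By \eqref{best} it has no endpoint in $[0,l]$. Hence it contains $[0,l]$.

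We claim that $s\ge u+q$. Otherwise the right endpoint of $A_s$ is greater than $l$, while $s<u+q<s+k$. Then $A_{u+q}$ does not contain this endpoint, contrary to \eqref{contain}. Thus $u+k+q\le s+k\le-N$, and \eqref{period} holds for $u<r\le u+k$. Applying \eqref{period} repeatedly we get
\[
y_{u+r}=\{r\ta\}-1\ \text{ for }0<r<k,\qquad y_{u+k}=l-l',\qquad y_{u+k+q}=2l-l'>l .
\]

Apply Corollary~\ref{star} at time $u$, with $e=0$ and the index $j$. This is possible because $q_{j-1}+q_j<k$. It shows that $\ph_u([l,1])$ lies within $C\eta_N$ of $X_u$.

It remains to consider $[0,l)$. The first positive record after $q$ is $k$, so this interval lies in $A_{u+r}$ for $0<r<k$. The points of $[0,l-l']$ have exit time $u+k$. Hence $\ph_u$ sends them into $X_{u+k}$, which meets $X_u$.

There is no negative record between $q_{j+1}$ and $k$, so $A_{u+r}\supset[-l',0]$ for $q_{j+1}<r<k$. By \eqref{period}, $A_{u+r}\supset[l-l',l]$ for $k<r<k+q$. So the points of $(l-l',l)$ have exit time $u+k+q$, and the same is true of the endpoint $l-l'$ of $A_{u+k}$. Hence $\ph_u$ sends $(l-l',l)$ into $X_{u+k+q}$, which meets $X_{u+k}$.

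By \eqref{eta} we conclude that $\dia Q_u\le C\eta_N$, so $u$ is the required time.
\end{proof}

\begin{lem}\label{away}
If $t$ is not eventually Sturmian, then $\ol{S_s}\cap H=\0$ for some $s$.
\end{lem}

\begin{proof}
Choose conflicts $(s,s')$ and $(s_1,s_1')$ with $s'<s_1$. Then $\partial Q_s\subset X_s\cup\dots\cup X_{s'}$. For $s\le r\le s'$ both endpoints of $A_r$ have exit times, because of the second conflict. They are not endpoints of other intervals, so by Lemma~\ref{exit} their $\ph_r$-images are not in $H_\tau$. Hence the two hoglets in Lemma~\ref{sizeX} are not attached to $H_\tau$.

As $\tau\to\ta$, these finitely many hoglets accumulate only on hoglets disjoint from $H$. The preimages of $\ol W\cup\{G=1\}$ under a fixed iterate also stay away from $H$. So the distance from $\partial Q_s$, and hence from $Q_s$, to $H_\tau$ is bounded below. It remains to apply \eqref{sector}.
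\end{proof}

\subsection{Sturmian angles}

\begin{prop}\label{sturm}
If all the open intervals $A_r$, $r\le0$, have a common point $\xi$, then $\imp(t)\subset H$.
\end{prop}

\begin{proof}
Fix $N$, and let $\kappa>0$ be the least distance from $\xi$ to an endpoint of $A_r$ with $-N\le r\le0$. Choose $j_1>j_0$ with $l_{j_1}<\kappa/2$. The endpoints of the intervals $A_r$ accumulate at $\xi$. So there is a time $s<-N-q_{j_1}-q_{j_1+1}$ and an endpoint $e$ of $A_s$ such that $|e-\xi|<\kappa/2$, and $e$ is closer to $\xi$ than all endpoints of $A_r$ with $s<r\le0$. Then $e\in A_r$ for $s<r\le0$. By Lemma~\ref{exit}, $X_s$ meets $H_\tau$.

Let $x\in\ol{A_s}$. If $x$ has no exit time, then $\ph_s(x)\in H_\tau$. Otherwise apply Lemma~\ref{gate} with $k=1-s$, or the remark following it. We get a list of boundedly many sets $X_\rho$ in which consecutive sets are close, the first set contains $\ph_s(x)$, and the last one meets $H_\tau$.

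All times $\rho$ in this list are less than $-N$. If the remark applies, or if $i\le j_1$, this follows from the choice of $s$. If $i>j_1$, it holds because $A_\rho$ has an endpoint at distance less than $\kappa$ from $\xi$. By \eqref{bd} and \eqref{eta}, $\partial Q_s$ lies in the $C\eta_N$-neighborhood of $H_\tau$.

The angle $t$ is not dyadic. By \eqref{sector}, $\imp(t)$ therefore lies in the topological hull of the closed $2C\eta_N$-neighborhood of $H$. Since $H$ is non-separating, these hulls shrink to $H$ as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $t$ be eventually Sturmian. Then the intervals $\ol{A_r}$ with $r\le-n$ have a common point for some $n$. This point is an endpoint of at most one of them. Increasing $n$, we may assume that Proposition~\ref{sturm} applies to $2^nt$. Since $f^n(\imp(t))=\imp(2^nt)$, we get $\imp(t)\subset T_n$.

Let $t\in\mathcal E$. By Proposition~\ref{small}, \eqref{sector} and Lemma~\ref{null}, the sets $\ol{S_s}$ shrink to a point. If $t$ is not dyadic, this point is $\imp(t)$. If $t$ is dyadic, then the connected set $\imp(t)$ lies in the union of the two points given by its two expansions, so it is again a point. By Lemma~\ref{away}, $z(t)\notin H$. The same holds for all angles $2^nt$, so $z(t)\notin T$.
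\end{proof}

\section{The structure of the Julia set}\label{struct}

First we join the points of $E$ to the tree $T$.

\begin{lem}\label{path}
Every point of $E$ is joined to $\al$ by a path in $K$.
\end{lem}

\begin{proof}
Let $t\in\mathcal E$. For each time $s$ and each $\tau$, Lemma~\ref{exit} places every point of the curve $\ph_s(\ol{A_s})$ in $H_\tau$ or in a hoglet of generation $|r|$, where $r$ is the exit time. Let $U_s(\tau)$ be the union of these finitely many sets. It is connected, and it meets $U_{s-1}(\tau)$ because $\ph_{s-1}$ and $\ph_s$ agree on $A_{s-1}\cap A_s$.

By a diagonal argument, choose a sequence $\tau\to\ta$ along which each $U_s(\tau)$ converges to a set $U_s$. Then $U_s$ is a connected union of finitely many hoglets and possibly $H$, so it is arcwise connected. Moreover, $U_0=H$ and $U_{s-1}\cap U_s\ne\0$.

Given a large $N$, let $s_N$ be the time provided by Proposition~\ref{small}, and let $s\le s_N$. As $[s_N,-N]$ contains a conflict, all points of $\ol{A_s}$ have exit times at most $-N$. So $U_s(\tau)$ consists of hoglets of generation at least $N$, and each of them meets $\ol{Q_s}\subset\ol{Q_{s_N}}$. Since $z(t)\in\ol{S_{s_N}}$, \eqref{sector} shows that $U_s$ lies within distance $(C_t+1)\eta_N$ of $z(t)$.

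Thus $U_s\to z(t)$ as $s\to-\infty$. Concatenating paths in $U_0,U_{-1},U_{-2},\dots$ we obtain a path from $\al$ to $z(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Impressions cover $J$. Every bounded Fatou component eventually maps to the Siegel disk, so it lies in $T$. By Theorem~\ref{main1}, $K$ is the disjoint union of $T$ and $E$. The set $T$ is arcwise connected by Theorem~\ref{hedge}, so Lemma~\ref{path} shows that $K$ is arcwise connected.

If two external rays land at the same point, then the orbit of this point contains $c$ or $\al$ \cite{sz00,zak00}, so the point lies in $T$. Hence the map $t\mapsto z(t)$ is one-to-one on $\mathcal E$. Together with Theorem~\ref{main1} this gives:
\begin{equation}\label{unique}
\text{if $t\in\mathcal E$ and $z(t)\in\imp(t')$, then $t'=t$.}
\end{equation}
The map $t\mapsto z(t)$ is continuous because impressions are upper semi-continuous. If $z(t_n)\to z(t)$ and $t'$ is a limit point of $(t_n)$, then $z(t)\in\imp(t')$, so $t'=t$. Hence the inverse map is continuous too. Finally, $f(z(t))=z(2t)$.
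\end{proof}

We use the following results of Borsuk \cite{bor54}. A dendroid has the fixed point property, and the closure of the union of an increasing sequence of arcs in a dendroid is an arc. Recall also that every subcontinuum of a dendroid is a dendroid, and that a non-degenerate dendroid is decomposable.

\begin{proof}[Proof of Theorem~\ref{main3}]
In the Cremer case $J=K$ has empty interior and does not separate the plane. Suppose that two subcontinua of $J$ had a disconnected intersection. By Janiszewski's theorem their union would have a bounded complementary domain. This domain would lie in $K$, which is impossible. Together with Theorem~\ref{main2} this shows that $J$ is a dendroid.

Suppose that a point $z=z(t)\in E$ is interior to an arc $\gamma\subset J$. Choose a Jordan disk $\Delta$ around $z$ which $\gamma$ cuts into two parts, both having $z$ on the boundary. As $U_\infty$ is dense, both parts contain points of $U_\infty$ arbitrarily near $z$. By \eqref{unique}, the B\"ottcher coordinates of these points tend to $e^{2\pi it}$. Consider the set of points of $U_\infty$ whose B\"ottcher coordinates lie in a small disk around $e^{2\pi it}$. It is connected, misses $\gamma$, and meets both parts of $\Delta$. It also lies in $\Delta$, because $\imp(t)=\{z\}$. This contradiction shows that $z$ is an endpoint.

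Write $[\al,x]$ for the arc in $J$ from $\al$ to $x$. If $x\in T$, then this arc passes through a finite chain of hoglets, entering each at its root.

Let $B^1,B^2,\dots$ be an infinite chain with roots $r_1,r_2,\dots$. The arcs $[\al,r_n]$ increase, so the closure of their union is an arc $[\al,z]$, and $r_n\to z$. By Lemma~\ref{null}, $B^n\to z$. The arc $[\al,z]$ is not contained in any $T_m$, so $z\in E$. Since $[\al,z]$ determines the chain, different chains have different limits.

Conversely, let $z\in E$. As $E$ consists of endpoints, all points $x\ne z$ of $[\al,z]$ lie in $T$. The finite chains of the arcs $[\al,x]$ increase as $x\to z$. They do not stabilize, because each $T_m$ is closed and $z\notin T_m$. Their union is an infinite chain. Its limit lies in $E\cap[\al,z]=\{z\}$.
\end{proof}

\begin{cor}\label{conseq}
If $\al$ is a Cremer point, then $J$ has the fixed point property and contains no non-degenerate indecomposable continuum. Every non-degenerate subcontinuum of $J$ contains an arc lying in $T$.
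\end{cor}

\begin{proof}
The first two claims hold for all dendroids. A non-degenerate subcontinuum contains an arc, and the interior of this arc misses $E$.
\end{proof}

Let us compare this description with the one for Siegel points of bounded type \cite{pet96}. Define the \emph{limb} of a hoglet $B$ attached to $H$ as the union of all chains starting with $B$, together with their limits. For bounded type the diameters of the limbs tend to zero, and collapsing each limb to its root is a retraction of $K$ onto $H$. In the Cremer case the hoglets and the chains behave in the same way as for bounded type, but the limbs do not.

\begin{prop}\label{limb}
If $\al$ is a Cremer point, then $\al$ belongs to the closure of the limb of $H'$. In particular, the map $J\to H$ collapsing each limb to its root is not continuous.
\end{prop}

\begin{proof}
By Yoccoz \cite{yoc95}, every neighborhood of $\al$ contains a cycle other than $\{\al\}$. Such a cycle misses $T$, so it lies in $E$. If the chain of one of its points starts with a hoglet of generation $n$, then the $f^n$-image of this point lies in the limb of $H'$. So this limb, whose root is $c\ne\al$, accumulates at $\al$.
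\end{proof}

This is why the proof cannot go through the shrinking of limbs, and why we had to select the pieces in Proposition~\ref{small}. The closest earlier estimates are the complex bounds of Yampolsky \cite{yam99} for critical circle maps and the butterfly bounds of Dudko, Lim and Lyubich \cite{dll26} for neutral renormalization. We use neither, and rely only on Theorems~\ref{hedge}, \ref{outer} and~\ref{bubble}. It remains open whether the way limbs accumulate on hoglets depends on $\ta$, and in particular whether all quadratic Cremer Julia sets are homeomorphic.

\end{document}
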